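\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\newtheorem{propABC}[thmABC]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}\newcommand{\bN}{\mathbb N}\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}
\newcommand{\dO}{\mathcal O}\newcommand{\dJ}{\mathcal J}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\rH}{H}\DeclareMathOperator{\Fu}{Fu}\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Nklt}{Nklt}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\dv}{div}

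\begin{document}

\title{Fujita's conjecture for multiples of nef adjoint divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quotation}
\noindent\small{\bf Abstract} --- We prove Fujita's freeness conjecture in its original form with two parameters: if $L$ is ample on a smooth projective $n$-fold and $K_X+tL$ is nef, then $m(K_X+tL)$ is globally generated as soon as $m+t>n+1$. The result extends to sums of different ample divisors and to klt pairs. We also obtain the optimal bound in the base point free theorem.
\end{quotation}

\setcounter{tocdepth}{1}{\scriptsize\tableofcontents}

\section{Introduction}

\subsection{Motivation}

Let $X$ be a smooth complex projective variety of dimension $n$, let $L$ be an ample divisor, and let $m,t$ be positive integers. Fujita \cite{Fuj87} conjectured that
\begin{equation}\label{eq:conj}
K_X+tL \text{ nef and } m+t>n+1\quad\Longrightarrow\quad m(K_X+tL)\text{ is globally generated},
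\end{equation}
see also \cite[\S1.2]{CKMSa}. The case $m=1$ became known as Fujita's freeness conjecture. It was settled for $n\le5$ in \cite{Rei88,EL93,Kaw97,YZ20}, and weaker bounds in all dimensions were obtained in \cite{AS95,GL,Han26}, among other works. A proof for $m=1$ and all $n$ recently appeared in \cite{OAI26}.

Chen, K\"uronya, Mustopa and Stix \cite{CKMSa,CKMSb} replace $tL$ by a sum of $t$ arbitrary ample divisors. Their convex Fujita number $\Fu(X)$ is the least number of summands from which on all the resulting adjoint divisors are globally generated, and in \cite{CKMSb} they follow it through the classification of surfaces. Conjecture \eqref{eq:conj} is about what happens with fewer summands. It says that each missing summand can be paid for by passing to the next multiple, provided that the adjoint divisor stays nef.

The case $m\ge2$ has a difficulty of its own. With $D=K_X+tL$ we have
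\[
mD-K_X=(m-1)D+tL.
\]
On a subvariety along which $D$ is trivial, the right hand side is only as positive as $tL$, however large $m$ is. A criterion that asks for large degree on every subvariety through a point therefore says nothing along the positive dimensional fibres of the contraction defined by $D$.

\subsection{Multiples of nef adjoint divisors}

We prove \eqref{eq:conj} in full, together with its convex variant.

\begin{thmABC}[see \S\ref{sec:proofAB}]\label{thm:A}
Let $X$ be a smooth projective variety of dimension $n$. Let $L_1,\dots,L_t$, with $t\ge1$, be ample divisors such that $D=K_X+L_1+\dots+L_t$ is nef. Then $mD$ is globally generated for all $m\ge1$ with $m+t>n+1$.
\end{thmABC}

For instance, $2(K_X+nL)$ and $3(K_X+(n-1)L)$ are globally generated whenever they are nef. The case $m=1$ amounts to $\Fu(X)\le n+1$. Theorem~\ref{thm:A} is a special case of a statement that allows singularities and is numerical in $L$.

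\begin{thmABC}[see \S\ref{sec:proofAB}]\label{thm:B}
Let $(X,B)$ be a projective klt pair of dimension $n$ and let $D$ be a nef Cartier divisor. Assume that
\[
aD-(K_X+B)\equiv tL
\]
for rational numbers $a$ and $t>0$ and an ample $\bQ$-divisor $L$ with $(L^{\dim V}\cdot V)\ge1$ for all subvarieties $V\subseteq X$. Then $mD$ is globally generated for all integers $m\ge a$ with $m-a+t\ge n+1$.
\end{thmABC}

\subsection{The effective base point free theorem}

Suppose now that $aD-(K_X+B)$ is merely nef and big. Koll\'ar \cite{Kol93} showed that $2(n+2)!\,(a+n)D$ is globally generated when $a\ge0$ is an integer, and Han \cite{Han26} gave a linear bound for a nef and big Cartier canonical divisor. Our construction yields the best possible bound.

\begin{thmABC}[see \S\ref{sec:proofC}]\label{thm:C}
Let $(X,B)$ be a projective klt pair and let $D$ be a nef Cartier divisor of numerical dimension $\nu$. If $aD-(K_X+B)$ is nef and big, then $mD$ is globally generated for all integers $m\ge a+\nu$.
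\end{thmABC}

In particular, if $X$ is klt and $K_X$ is Cartier, nef and big, then $|mK_X|$ is base point free for all $m\ge n+2$. Classical examples show that the constants are right.

\begin{propABC}[see \S\ref{sec:examples}]\label{prop:D}
The bound of Theorem~\ref{thm:A} is sharp for all $1\le t\le n$ with $n-t$ even. The bound of Theorem~\ref{thm:C} is sharp in every dimension.
\end{propABC}

\begin{rmk}
We do not know whether Theorem~\ref{thm:A} can be improved when $n-t$ is odd. We do not treat log canonical pairs, and our method does not give Fujita's very ampleness conjecture.
\end{rmk}

\subsection{The method}

We build on the method of \cite{OAI26}. There one minimizes an exponential average of vanishing orders over valuations and over bases of a single space $\rH^0(X,kL)$. Four ideas come from that paper: this minimization, the use of flag varieties to find a minimizer, the exclusion of large centres by a first variation and the Brunn--Minkowski inequality, and the final perturbation by an ideal. We need them in a different setting and prove everything that we use.

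Three further ingredients lead to Theorem~\ref{thm:B}. First, we sum over the whole bigraded section ring of $D$ and $L$ with exponential weights, as one does for the volume of a cone singularity \cite{MSY08,Li18}. The weight attached to $D$ alone then forces the centre of a minimizer into a fibre of the contraction. Second, the divisor attached to a minimizer contains a copy of $D$ that misses the centre and can be discarded. Third, we let the weight attached to $L$ vary. Either the minimizer uses all of $tL$, which saves $t$ copies of $D$, or it isolates a point of the fibre with fewer than $t-1$ copies of $L$. In a fibre of positive dimension the latter is impossible.

\section{Conventions and preliminaries}

\subsection{Conventions}

The base field is $\bC$, varieties are irreducible, points are closed, and $0\in\bN$. Throughout, $(X,B)$ is a projective klt pair of dimension $n\ge1$, with $B$ an effective $\bQ$-divisor. We write $|\gamma|$ for the sum of the entries of a vector $\gamma$. For nef $\bQ$-divisors $M,M'$ and a subvariety $V$ of dimension $d\ge1$ we have, by \cite[\S1.6]{Laz04},
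\begin{equation}\label{eq:KT}
((M+M')^d\cdot V)^{1/d}\ge (M^d\cdot V)^{1/d}+(M'^d\cdot V)^{1/d}.
\end{equation}
We use the base point free theorem \cite[Theorem 3.3]{KM98} in the following form. If $D$ is nef and Cartier and $aD-(K_X+B)$ is nef and big for some $a$, then $D\sim f^*H$ for a morphism $f\colon X\to Z$ with $f_*\dO_X=\dO_Z$ and an ample Cartier divisor $H$ on $Z$.

\subsection{Valuations}

By a valuation we mean a quasi-monomial valuation of $\bC(X)$, possibly trivial. We write $c(v)\subseteq X$ for its centre, a closed subvariety, and $A(v)$ for its log discrepancy with respect to $(X,B)$. Sections of line bundles are evaluated in local frames.

Let $\pi\colon Y\to X$ be a log resolution, with a simple normal crossing divisor $\sum E_j$ that contains the exceptional locus and the strict transform of $B$. A \emph{stratum} $\sigma$ is an irreducible component of an intersection of some of the $E_j$, or $Y$ itself. The monomial valuations at the generic point of $\sigma$, with nonnegative weights on the $E_j\supseteq\sigma$, form a simplicial cone $C_\sigma$. We call an ideal $\fa$ \emph{resolved} if $\fa\dO_Y$ is the ideal of a divisor supported on $\sum E_j$. The following facts are standard, see \cite{JM12,BJ20}.
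\begin{enumerate}
\item[(V1)] On $C_\sigma$ the function $A$ is linear, and positive away from $0$. The function $w\mapsto w(\fa)$ is continuous for all $\fa\neq0$, and linear if $\fa$ is resolved. Each $w\in C_\sigma$ has $c(w)\supseteq\pi(\sigma)$. Nonzero rational points of $C_\sigma$ are multiples of valuations $\ord_E$, with $E$ a prime divisor over $X$.
\item[(V2)] Let $\sigma$ be the smallest stratum containing the centre on $Y$ of a valuation $w$. There is a \emph{retraction} $\bar w\in C_\sigma$ with $A(\bar w)\le A(w)$ and $\bar w(\fa)=w(\fa)$ for all resolved $\fa$.
\end{enumerate}

\begin{lem}\label{lem:closed}
Let $S$ be a variety, let $\fa\subseteq\dO_{X\times S}$ be an ideal all of whose restrictions $\fa_s\subseteq\dO_X$ are nonzero, and let $b>0$ be rational. Then the set of $(x,s)$ such that $(X,B,\fa_s^b)$ is not klt at $x$ is Zariski closed.
\end{lem}

\begin{proof}
This is the well known semicontinuity of log canonical thresholds. A log resolution of the family restricts to log resolutions of the fibres over a dense open subset of $S$, so the set is constructible by Noetherian induction. It remains to treat specialization along a smooth curve $S$ with a map $s\mapsto x(s)\in X$. If $(X,B,\fa_0^b)$ is klt at $x(0)$, then the total space is klt near $(x(0),0)$ by inversion of adjunction \cite[Theorem 5.50]{KM98}. Hence $(X,B,\fa_s^b)$ is klt at $x(s)$ for general $s$.
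\end{proof}

\subsection{Non-klt loci}

Let $\Theta$ be an effective $\bR$-divisor with $K_X+\Theta$ being $\bR$-Cartier. The multiplier ideal $\dJ(X,\Theta)$ defines a scheme supported on the non-klt locus $\Nklt(X,\Theta)$. Let $f\colon X\to Z$ be a morphism to a projective variety with $f_*\dO_X=\dO_Z$. We use the following results; for the first two see \cite[Chapter 3]{Fjn17} and \cite[Theorem 5.48]{KM98}.
\begin{enumerate}
\item[(N1)] If $P$ is Cartier and $P-(K_X+\Theta)$ is $f$-ample, then $\mathrm R^1f_*(\dJ(X,\Theta)\otimes\dO_X(P))=0$. In particular, if $-(K_X+\Theta)$ is $f$-ample, then $\Nklt(X,\Theta)$ meets each fibre of $f$ in a connected set.
\item[(N2)] On a log resolution of $(X,\Theta)$, the union of the divisors of log discrepancy $\le0$ has connected fibres over $X$.
\item[(N3)] (Fujino \cite[Theorem 1.8]{Fjn25}) Assume that, over a neighbourhood of $z\in Z$, the divisor $-(K_X+\Theta)$ is $f$-ample and $\Nklt(X,\Theta)$ is finite over $Z$. If some curve in $f^{-1}(z)$ meets $\Nklt(X,\Theta)$, then there is a curve $C\subseteq f^{-1}(z)$ with $-(K_X+\Theta)\cdot C\le1$.
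\end{enumerate}

\begin{defi}
A class $\xi\in N^1(X)_\bR$ \textbf{isolates} a nonempty closed set $N\subseteq X$ if there are effective $\bR$-Cartier divisors $\Delta$, with classes arbitrarily close to $\xi$, such that $N$ is a connected component of $\Nklt(X,B+\Delta)$.
\end{defi}

\begin{lem}\label{lem:free}
Let $P$ be the pullback of a Cartier divisor on $Z$. Assume that $\xi$ isolates a subset $N$ of $f^{-1}(z)$ and that $P-(K_X+B)-\xi$ is ample. Then $|P|$ has no base point on $f^{-1}(z)$.
\end{lem}

\begin{proof}
Choose $\Delta$ as in the definition with $P-(K_X+B+\Delta)$ ample. The line bundle $\dO_X(P)$ is trivial near $f^{-1}(z)$. So on the scheme defined by $\dJ(X,B+\Delta)$ it has a section that generates along $N$ and is zero on the other connected components. By (N1) over a point, this section extends to $X$. The extension comes from $Z$, hence it has no zero on the fibre.
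\end{proof}

The next lemma says that isolating a point of a nontrivial fibre has a definite cost.

\begin{lem}\label{lem:cost}
Let $T=f^{-1}(z)$ have positive dimension, and let $L$ be an ample $\bQ$-divisor with $(L\cdot C)\ge1$ for all curves $C\subseteq T$. If $\xi$ isolates a point $x\in T$, then $-(K_X+B)-\xi-L$ is not $f$-ample.
\end{lem}

\begin{proof}
Otherwise there is an effective $\Theta=B+\Delta$ such that $-(K_X+\Theta)-L$ is $f$-ample and $x$ is an isolated point of $\Nklt(X,\Theta)$. As $T$ is connected, it contains a curve through $x$.

Suppose first that $L$ is numerically equivalent over $Z$ to a Cartier divisor $L_0$. By (N1) with $P=-L_0$, the bundle $\dO_X(-L_0)$ has a section near $T$ that does not vanish at $x$. This is absurd, because $-L_0$ has negative degree on our curve.

In general, (N1) gives $\Nklt(X,\Theta)\cap T=\{x\}$. So $\Nklt(X,\Theta)=\{x\}$ over a neighbourhood of $z$. By (N3) there is a curve $C\subseteq T$ with $1\ge-(K_X+\Theta)\cdot C>(L\cdot C)$, a contradiction.
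\end{proof}

Conjecture \eqref{eq:conj} needs only the first case of this proof, and so it does not depend on (N3).

\subsection{A lattice point estimate}

\begin{lem}\label{lem:lattice}
Let $d,q\ge1$ and $c\ge q^d+d$ be integers. Let $G_l\subseteq\bN^d$, for $l\ge0$, be finite nonempty sets with
\begin{equation}\label{eq:G}
G_d\supseteq\{0,1\}^d\qquad\text{and}\qquad (d!\,\#G_l)^{1/d}\ge q(l-q^d).
\end{equation}
Let $U_j\subseteq\bN^d$, for $j\in\bZ$, be finite sets, empty for $j<0$, with $U_j+G_l\subseteq U_{j+l}$. Then
\[
\sum_{\gamma\in U_j}|\gamma|\ \ge\ dq\sum_{l>c}\#U_{j-l}-\frac d2\,\#U_j .
\]
\end{lem}

\begin{proof}
Put $h_j=(d!\,\#U_j)^{1/d}$. Let $l>c$ and assume $U_{j-l}\ne\emptyset$. The sum of $U_{j-l}+[0,1]^d$ and $G_{l-d}+[0,1]^d$ equals $U_{j-l}+G_{l-d}+\{0,1\}^d+[0,1]^d$, which lies in $U_j+[0,1]^d$. So the Brunn--Minkowski inequality gives $h_j\ge h_{j-l}+q(l-c)$. Whether or not $U_{j-l}$ is empty, we obtain $h_{j-l}\le\max\{h_j-q(l-c),0\}$.

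Among subsets of $\bR_{\ge0}^d$ of volume $h_j^d/d!$, the simplex $\{|y|\le h_j\}$ minimizes the integral of $|y|$. Applied to $U_j+[0,1]^d$ this yields
\[
\sum_{\gamma\in U_j}\Big(|\gamma|+\frac d2\Big)\ge\frac d{d!}\int_0^{h_j}(h_j-s)^d\,ds
\ge\frac{dq}{d!}\sum_{i\ge1}\max\{h_j-qi,0\}^d\ge dq\sum_{l>c}\#U_{j-l}.\qedhere
\]
\end{proof}

\section{A variational problem on the section ring}

In this section $f\colon X\to Z$ is a surjective morphism onto a projective variety of dimension $\nu\ge1$. We fix a point $z\in Z$ and put $T=f^{-1}(z)$. Our goal is the following theorem.

\begin{thm}\label{thm:isolate}
Let $H$ be an ample $\bQ$-divisor on $Z$ with $(H^{\dim V}\cdot V)\ge1$ for all subvarieties $V\ni z$, and let $\delta>0$.
\begin{enumerate}
\item There is a real number $\alpha\le\nu+\delta$ such that $\alpha f^*H$ isolates a subset of $T$.
\item Let $L$ be an ample $\bQ$-divisor on $X$ with $(L^{\dim W}\cdot W)\ge1$ for all subvarieties $W\subseteq T$, and let $\tau>0$. Then there are real numbers $\alpha,\beta$ such that $\alpha f^*H+\beta L$ isolates a subset $N\subseteq T$ and one of the following holds:
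\begin{enumerate}
\item $\beta=\tau$ and $\alpha\le n+1-\tau+\delta$, or
\item $\beta\le\tau-1$ and $N$ is a point.
\end{enumerate}
\end{enumerate}
\end{thm}

We prove both parts at once. For (1) put $\rho=1$ and $e=\nu+1$, and omit below every term that involves the index $2$ or $\tau$. For (2) put $\rho=2$ and $e=n+2$.

\subsection{The functional}

Let $M_1=f^*H$ and $M_2=L$. Choose an integer $q\ge1$ such that $qH$ and $qL$ are very ample Cartier divisors. Let $\varphi_1$ be $f$ followed by the embedding given by $|qH|$, and let $\varphi_2$ be the embedding given by $|qL|$. For $u\in\bN^\rho$ put
\[
R_u=\rH^0(X,\,qu_1M_1+qu_2M_2).
\]
Then $\dim R_u=O(|u|^{e-\rho})$. We write $\mathbf e_i$ for the standard basis vectors of $\bZ^\rho$.

Fix $0<\mu_0<1$ and $e'>e$ with $e'/\mu_0\le e+\delta$. Put $c=q^n+n$, and for real $k>0$ put $\theta=\theta(k)=\exp(-q\mu_0/k)$. We choose three more constants in order. Since $q\theta^{c+1}/(1-\theta)=k/\mu_0+O(1)$ as $k\to\infty$, there is $k_0>0$ with
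\begin{equation}\label{eq:k0}
q\Big(\frac{\theta^{c+1}}{1-\theta}-1\Big)>k+\frac12\qquad\text{for all }k\ge k_0.
\end{equation}
Since $\sum_u\theta^{|u|}\dim R_u=O(k^e)$, there is $k_1>k_0$ with
\begin{equation}\label{eq:k1}
k_1^{-e'}\sum_{u\in\bN^\rho}\theta(k_1)^{|u|}\dim R_u<k_0^{-e'}.
\end{equation}
Finally there is an integer $K\ge1$ such that the box $\Gamma=\{0,\dots,K\}^\rho$ satisfies
\begin{equation}\label{eq:K}
\frac{\theta^K}{1-\theta}\sum_{u\in\Gamma}\dim R_u\le1\qquad\text{for all }k\le k_1.
\end{equation}

A \emph{parameter} is a pair $p=(k,\mu)$ with $k\in[k_0,k_1]$ and $\mu=(\mu_1,\mu_2)$, where $\mu_1=\mu_0$ and $\mu_2\ge\mu_0$. Let $I$ be the set of pairs $\iota=(u,j)$ with $u\in\Gamma$ and $1\le j\le\dim R_u$, and write $u_\iota=u$. A \emph{basis} $(s_\iota)_{\iota\in I}$ consists of a basis of each $R_u$ with $u\in\Gamma$. It is \emph{adapted} to a valuation $v$ if every subspace $\{s\in R_u:v(s)\ge b\}$ is spanned by basis elements. For $r\ge0$ and $\lambda\in\bR_{\ge0}^I$ define
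\[
\Psi(r,\lambda,p)=r+\log\sum_{\iota\in I}\exp\Big(-\frac{q\,\mu\cdot u_\iota+\lambda_\iota}{k}\Big)+\tau\mu_2-e'\log k .
\]
This function is strictly increasing in $r$ and strictly decreasing in each $\lambda_\iota$. We put
\[
\Phi(v,p)=\Psi\big(A(v),(v(s_\iota))_\iota,p\big)\qquad\text{for a basis adapted to }v.
\]
After sorting within each degree, the values of $v$ on an adapted basis dominate its values on any other basis. So $\Phi$ is well defined, and
\begin{equation}\label{eq:anybasis}
\Phi(v,p)\le\Psi\big(A(v),(v(s_\iota))_\iota,p\big)\qquad\text{for every basis}.
\end{equation}
Let $\Phi_{\min}$ be the infimum of $\Phi(v,p)$ over all parameters $p$ and all valuations $v$ whose centre meets $T$. A \textbf{minimizer} is such a pair with $\Phi(v,p)=\Phi_{\min}$.

Given $(v,p)$ and a basis adapted to $v$, we use the notation
\[
\omega_\iota=\exp\Big(-\frac{q\,\mu\cdot u_\iota+v(s_\iota)}k\Big),\qquad
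Q_u=\sum_{u_\iota=u}\omega_\iota,\qquad Q=\sum_{u\in\Gamma}Q_u,\qquad
\alpha_i=\frac q{kQ}\sum_{u\in\Gamma}u_iQ_u .
\]
Here $Q_u=0$ for $u\notin\Gamma$. Note that $Q\ge Q_0=1$.

\begin{lem}\label{lem:shift}
If $\mu_i=\mu_0$, then
\[
q\sum_{u\in\Gamma}\sum_{l>c}\theta^l\,Q_{u-l\mathbf e_i}>\Big(k+\frac12\Big)Q.
\]
\end{lem}

\begin{proof}
We have $Q_u\le\theta^{u_i}\dim R_u$. So by \eqref{eq:K} the double sum equals
\[
\sum_{u\in\Gamma}Q_u\sum_{c<l\le K-u_i}\theta^l\ \ge\ \sum_{u\in\Gamma}Q_u\,\frac{\theta^{c+1}-\theta^{K-u_i+1}}{1-\theta}\ \ge\ \frac{\theta^{c+1}}{1-\theta}\,Q-1.
\]
Now use $Q\ge1$ and \eqref{eq:k0}.
\end{proof}

\subsection{Existence of minimizers}

Let $\Fl$ be the product of the varieties of complete flags in the $R_u$, for $u\in\Gamma$. For $F\in\Fl$ and $\iota=(u,j)$, let $\fb_\iota(F)$ be the base ideal of the $j$-dimensional member of the flag in $R_u$. A basis adapted to $v$, sorted by decreasing value in each degree, spans a flag with $v(\fb_\iota(F))=v(s_\iota)$. Conversely, a basis spanning a given flag has $v(s_\iota)\ge v(\fb_\iota(F))$. Hence
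\begin{equation}\label{eq:flags}
\Phi(v,p)=\min_{F\in\Fl}\Psi\big(A(v),(v(\fb_\iota(F)))_\iota,p\big).
\end{equation}
For $\lambda\in\bQ_{\ge0}^I$ let $\Sigma(\lambda)\subseteq X\times\Fl$ be the set of $(x,F)$ for which there is a prime divisor $E$ over $X$ with $x\in c(E)$ and $\ord_E\fb_\iota(F)\ge\lambda_\iota A(E)$ for all $\iota$.

The set $\Sigma(\lambda)$ is Zariski closed. This is clear for $\lambda=0$. Otherwise choose an integer $l\ge1$ such that $l/\lambda_\iota$ is an integer whenever $\lambda_\iota>0$. The condition then says that $(X,B,\fa^{1/l})$ is not klt at $x$, where $\fa=\sum_{\lambda_\iota>0}\fb_\iota(F)^{l/\lambda_\iota}$, and Lemma~\ref{lem:closed} applies.

\begin{prop}\label{prop:exist}
A minimizer exists. Every minimizer satisfies
\[
\alpha_1+\alpha_2\le e+\delta\qquad\text{and}\qquad\alpha_2\le\tau,
\]
and $\alpha_2=\tau$ unless $\mu_2=\mu_0$.
\end{prop}

\begin{proof}
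Take a minimizing sequence $(v_j,p_j)$, with flags $F_j$ that realize \eqref{eq:flags}. By (V1) we may take the $v_j$ to be positive multiples of divisorial valuations. As $Q\ge1$, both $A(v_j)$ and $p_j$ are bounded. The ratios $v_j(\fb_\iota(F_j))/A(v_j)$ are bounded as well. Indeed, if one entry of $\lambda$ tends to infinity and the others are $0$, then the closed sets $\Sigma(\lambda)$ decrease and have empty intersection, so one of them is empty. Passing to a subsequence, we may assume that $p_j\to p$, that $A(v_j)\to r$, and that the ratios converge to some $\lambda\in\bR^I_{\ge0}$. Thus $\Phi_{\min}=\Psi(r,r\lambda,p)$. If $\lambda=0$, then the trivial valuation gives a minimizer, so assume $\lambda\ne0$.

Let $\lambda'$ run through an increasing sequence of nonzero vectors in $\bQ_{\ge0}^I$ with limit $\lambda$, such that $\lambda'_\iota<\lambda_\iota$ whenever $\lambda_\iota>0$. The closed sets $\Sigma(\lambda')\cap(T\times\Fl)$ are nonempty and decreasing, so they have a common point $(x,F)$. Fix a log resolution on which all $\fb_\iota(F)$ are resolved. By (V2) and rescaling, for each $\lambda'$ there are a stratum $\sigma$ with $x\in\pi(\sigma)$ and a $w\in C_\sigma$ with $A(w)=1$ and $w(\fb_\iota(F))\ge\lambda'_\iota$ for all $\iota$. These $w$ lie in finitely many compact simplices. So there is such a $w$ with $w(\fb_\iota(F))\ge\lambda_\iota$ for all $\iota$, and then $(rw,p)$ is a minimizer.

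Now let $(v,p)$ be any minimizer. For $k=k_0$ we have $\Phi\ge\tau\mu_0-e'\log k_0$. By \eqref{eq:k1}, the trivial valuation with $k=k_1$ and $\mu_2=\mu_0$ gives a smaller value. Hence $k>k_0$ and
\[
0\ge k\,\frac{\partial\Phi}{\partial k}=\mu_1\alpha_1+\mu_2\alpha_2+\frac1{kQ}\sum_\iota\omega_\iota v(s_\iota)-e'\ge\mu_0(\alpha_1+\alpha_2)-e'.
\]
This is the first inequality. Finally, $\partial\Phi/\partial\mu_2=\tau-\alpha_2$ is nonnegative, and it vanishes if $\mu_2>\mu_0$.
\end{proof}

A minimizer also competes with valuations that are centred away from $T$, in the following sense.

\begin{lem}\label{lem:transfer}
Let $W\subseteq X$ be a subvariety that meets $T$, and let $p$ be a parameter. Then every dense open subset of $W$ contains a point $x$ such that $\Phi(w,p)\ge\Phi_{\min}$ for all nontrivial valuations $w$ with $x\in c(w)$.
\end{lem}

\begin{proof}
Call $\lambda\in\bQ_{\ge0}^I$ \emph{bad} if $\Psi(r,r\lambda,p)<\Phi_{\min}$ for some $r>0$. For bad $\lambda$ the image of $\Sigma(\lambda)$ in $X$ is closed, and by \eqref{eq:flags} it misses $T$. So it does not contain $W$. There are only countably many $\lambda$, so we can choose $x$ outside all these images. Suppose $x\in c(w)$ and $\Phi(w,p)<\Phi_{\min}$. By (V1) and \eqref{eq:anybasis} we may take $w$ to be a multiple of a divisorial valuation. Choose $F$ as in \eqref{eq:flags} and round the numbers $w(\fb_\iota(F))/A(w)$ down to nearby nonnegative rationals. This gives a bad $\lambda$ with $(x,F)\in\Sigma(\lambda)$, a contradiction.
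\end{proof}

\subsection{Centres of minimizers}

\begin{prop}\label{prop:centre}
Let $(v,p)$ be a minimizer. Then $c(v)\subseteq T$. If $\rho=2$ and $\mu_2=\mu_0$, then $c(v)$ is a point.
\end{prop}

\begin{proof}
Suppose not, and put $W=c(v)$. If $W\not\subseteq T$ let $i=1$, and otherwise let $i=2$. In both cases $\mu_i=\mu_0$, and the projective variety $V=\varphi_i(W)$ has dimension $d\ge1$. By the assumptions of Theorem~\ref{thm:isolate}, its degree is at least $q^d$.

\smallskip\emph{Step 1: coordinates.}
Choose a log resolution $\pi\colon Y\to X$ and a stratum $\sigma$ such that $v$ lies in the relative interior of $C_\sigma$. Then $\pi(\sigma)=W$. Let $\eta\in\sigma$ be a general point. It lies on no $E_j$ that does not contain $\sigma$, the map $\sigma\to V$ is smooth at $\eta$, and $V$ is smooth at the image of $\eta$. Choose linear forms $t_0,\dots,t_d$, with $t_0$ nonzero at that image, such that the $y_j=t_j/t_0$ are local coordinates on $V$ centred there. We get local coordinates $(y',y'',y)$ on $Y$ at $\eta$, where $y'$ consists of equations of the $E_j\supseteq\sigma$, where $y=(y_1,\dots,y_d)$, and where $y''$ completes the system.

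For $\varepsilon>0$ let $v_\varepsilon$ be the monomial valuation that has the weights of $v$ on $y'$, weight $0$ on $y''$, and weight $\varepsilon$ on each $y_j$. Its centre contains $\pi(\eta)$, and
\[
A(v_\varepsilon)=A(v)+d\varepsilon.
\]
Order the exponents $(\gamma',\gamma'',\gamma)$ of monomials first by their $v$-weight, then by $|\gamma|$, then lexicographically. The \emph{initial exponent} of a nonzero section is the least exponent in its Taylor series at $\eta$. It is additive in products. By Gaussian elimination, a finite dimensional space of power series has a basis with distinct initial exponents, and these are all the initial exponents of that space. Choose such a basis in each $R_u$. It is adapted to $v$. If $\gamma_\iota$ is the $\gamma$-part of the initial exponent of $s_\iota$, then for small $\varepsilon$ and all $\iota\in I$ we have
\[
v_\varepsilon(s_\iota)=v(s_\iota)+\varepsilon|\gamma_\iota|.
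\]

\smallskip\emph{Step 2: forms on $V$.}
Let $g$ be a form of degree $l$ that does not vanish on $V$. The restriction of $g/t_0^l$ to $\sigma$ is a nonzero power series in $y$ alone. So the pullback of $g$ to $R_{l\mathbf e_i}$ has an initial exponent of the shape $(0,0,\gamma)$. Let $G_l\subseteq\bN^d$ be the set of $\gamma$ that occur. Then $l\mapsto\#G_l$ is the Hilbert function of $V$.

These sets satisfy \eqref{eq:G}. The monomials in $t_0,\dots,t_d$ show that $G_d\supseteq\{0,1\}^d$. A general linear projection maps $V$ birationally onto a hypersurface of degree at least $q^d$ in $\bP^{d+1}$. Comparing Hilbert functions, we get for $l\ge q^d$
\[
\#G_l\ge\sum_{j=0}^{q^d-1}\binom{l-j+d}{d}\ge\frac{q^d(l-q^d)^d}{d!}.
\]

\smallskip\emph{Step 3: the first variation.}
Fix $(\gamma',\gamma'')$, and let $U_u$ be the set of $\gamma$ such that $(\gamma',\gamma'',\gamma)$ is an initial exponent of $R_u$. Then $U_u+G_l\subseteq U_{u+l\mathbf e_i}$, so Lemma~\ref{lem:lattice} gives
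\[
\sum_{\gamma\in U_u}|\gamma|\ge dq\sum_{l>c}\#U_{u-l\mathbf e_i}-\frac d2\,\#U_u .
\]
The weight $\omega_\iota$ of a basis element depends only on its degree $u$ and on $\gamma'$. It is $\theta^l$ times the weight that belongs to $u-l\mathbf e_i$ and $\gamma'$. Multiply the inequality by this weight, and sum over $(\gamma',\gamma'')$ and $u\in\Gamma$. By Lemma~\ref{lem:shift} we find
\[
\sum_{\iota\in I}\omega_\iota|\gamma_\iota|\ge dq\sum_{u\in\Gamma}\sum_{l>c}\theta^lQ_{u-l\mathbf e_i}-\frac d2\,Q>dkQ.
\]
Therefore the right derivative of $\Psi(A(v_\varepsilon),(v_\varepsilon(s_\iota))_\iota,p)$ at $\varepsilon=0$ is
\[
d-\frac1{kQ}\sum_\iota\omega_\iota|\gamma_\iota|<0.
\]
By \eqref{eq:anybasis} we get $\Phi(v_\varepsilon,p)<\Phi_{\min}$ for small $\varepsilon$. As $\eta$ varies, the points $\pi(\eta)$ cover a dense open subset of $W$. This contradicts Lemma~\ref{lem:transfer}.
\end{proof}

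\subsection{The divisor of a minimizer}

\begin{prop}\label{prop:divisor}
Let $(v,p)$ be a minimizer and let $i$ be an index with $\mu_i=\mu_0$. Then
\[
\alpha_1M_1+\alpha_2M_2-M_i
\]
isolates a subset $N\subseteq T$ such that $\varphi_i(N)$ is a point.
\end{prop}

\begin{proof}
We keep $p$ fixed. By Proposition~\ref{prop:centre}, for every minimizer $(w,p)$ the centre $c(w)$ lies in $T$ and is mapped to a point by $\varphi_i$. In particular $v$ is nontrivial, so $r=A(v)>0$.

\smallskip\emph{Step 1: the divisor.}
Let $s\in R_{\mathbf e_i}$ be the pullback of a linear form that does not vanish at $\varphi_i(c(v))$. Multiplication by $s$ preserves $v$. So, by induction on $u_i$ and starting from $1\in R_0$, we can choose a basis adapted to $v$ whose part in $R_{u+\mathbf e_i}$ contains $s$ times its part in $R_u$. The section $s$ is itself a basis element. Put
\[
\Delta=\frac1{kQ}\sum_{\iota\in I}\omega_\iota\dv(s_\iota)\equiv\alpha_1M_1+\alpha_2M_2 .
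\]
In degree $u$, the basis elements that are $s^l$ times a basis element have total weight $\theta^lQ_{u-l\mathbf e_i}$. Hence Lemma~\ref{lem:shift} shows
\begin{equation}\label{eq:remove}
\Delta\ge\frac1{kQ}\Big(\sum_{u\in\Gamma}\sum_{l\ge1}\theta^lQ_{u-l\mathbf e_i}\Big)\dv(s)\ge\frac1q\dv(s),\qquad\text{where }\frac1q\dv(s)\equiv M_i.
\end{equation}

\smallskip\emph{Step 2: critical strata.}
Let $\pi\colon Y\to X$ be a log resolution on which all $\dv(s_\iota)$ are resolved. For a nontrivial valuation $w$ put $\lambda(w)=(w(s_\iota)/A(w))_\iota$. Put $\lambda^*=\lambda(v)$ and $\ell(\lambda)=\frac1{kQ}\sum\omega_\iota\lambda_\iota$, so that $\ell(\lambda(w))=w(\Delta)/A(w)$. For each stratum $\sigma\ne Y$ the set $\Lambda_\sigma=\lambda(C_\sigma\setminus0)$ is a rational polytope. Call such a $\sigma$ \emph{admissible} if $\pi(\sigma)$ meets $T$, and \emph{critical} if in addition $\lambda^*\in\Lambda_\sigma$. We claim the following.
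\begin{enumerate}
\item[(i)] A critical stratum exists.
\item[(ii)] If $\sigma$ is admissible and $\lambda\in\Lambda_\sigma$ satisfies $\lambda\ge\lambda^*$ in every entry, then $\lambda=\lambda^*$.
\item[(iii)] If $\sigma$ is critical, then $\pi(\sigma)\subseteq T$ and $\varphi_i(\pi(\sigma))$ is a point.
\item[(iv)] We have $\ell(\lambda^*)=1$, and $\ell\le1$ on $\Lambda_\sigma$ for critical $\sigma$.
\end{enumerate}
The retraction $\bar v$ has the same values as $v$ on the basis. By \eqref{eq:anybasis} and minimality it has $A(\bar v)=r$, which proves (i). Claim (ii) holds because $\Phi_{\min}\le\Psi(r,r\lambda,p)$ and $\Psi$ is strictly decreasing in $\lambda$. If $\sigma$ is critical, choose $w^*\in C_\sigma$ with $A(w^*)=r$ and $\lambda(w^*)=\lambda^*$. Then $(w^*,p)$ is a minimizer whose centre contains $\pi(\sigma)$, which proves (iii). Moreover, $w^*$ minimizes the function $w\mapsto\Psi(A(w),(w(s_\iota))_\iota,p)$ on $C_\sigma$. The derivative of this function at $w^*$ in the direction $w\in C_\sigma$ is $A(w)-w(\Delta)$. It is nonnegative, and it is zero for $w=w^*$. This proves (iv).

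Let $Y_0$ be the union of the critical strata. If a stratum $\sigma'$ lies in a critical stratum $\sigma$, then it is admissible by (iii), and it is critical because $\Lambda_{\sigma'}\supseteq\Lambda_\sigma$. So by (iv) every $E_j$ that meets $Y_0$ has $A(E_j)\ge\ord_{E_j}\Delta$. Together with (V2) this gives
\begin{equation}\label{eq:sublc}
A(E)\ge\ord_E\Delta\quad\text{for all prime divisors $E$ over $X$ whose centre on $Y$ meets }Y_0.
\end{equation}

\smallskip\emph{Step 3: an auxiliary ideal.}
Pick a critical $\sigma_0$, and consider the face of $\Lambda_{\sigma_0}$ that has $\lambda^*$ in its relative interior. On this face $\ell$ equals $1$, and the entry belonging to $s$ vanishes. Choose a rational point $\lambda'$ of the face close to $\lambda^*$. If $\sigma$ is admissible but not critical, then by (ii) the compact set $\Lambda_\sigma$ misses $\lambda^*+\bR^I_{\ge0}$. So we may assume that it also misses $\lambda'+\bR_{\ge0}^I$. If $\sigma$ is critical and $\lambda\in\Lambda_\sigma$ satisfies $\lambda\ge\lambda'$, then $\lambda=\lambda'$, because $\ell(\lambda)\le1=\ell(\lambda')$ and $\ell$ has positive coefficients.

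Choose an integer $l\ge1$ such that $l/\lambda'_\iota$ is an integer whenever $\lambda'_\iota>0$, and put
\[
\fa=\sum_{\lambda'_\iota>0}\dO_X\Big(-\frac l{\lambda'_\iota}\dv(s_\iota)\Big),\qquad g(E)=\frac{\ord_E\fa}l=\min_{\lambda'_\iota>0}\frac{\ord_Es_\iota}{\lambda'_\iota}.
\]
Call a prime divisor $E$ over $X$ \emph{special} if $c(E)$ meets $T$ and $g(E)\ge A(E)$. Special divisors exist, since $\lambda'$ comes from a rational point of $C_{\sigma_0}$. Let $E$ be special, with retraction $w\in C_\sigma$. Then $\sigma$ is admissible and $\lambda(w)\ge\lambda(\ord_E)\ge\lambda'$. So $\sigma$ is critical and both inequalities are equalities. We conclude that
\begin{equation}\label{eq:special}
\text{the centre of $E$ on $Y$ lies in }Y_0,\qquad g(E)=A(E)=\ord_E\Delta,\qquad\ord_Es=0.
\end{equation}
By (iii) the centre $c(E)$ lies in $T$ and is mapped to a point by $\varphi_i$. As $s$ is the pullback of a linear form and $\ord_Es=0$, the centre $c(E)$ is disjoint from $\dv(s)$.

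\smallskip\emph{Step 4: perturbation.}
Let $Y'\to Y$ be a log resolution whose simple normal crossing divisor $\sum E'_j$ resolves $\fa$ and all $\dv(s_\iota)$. Twist $\fa$ by an ample line bundle so that it is globally generated, take the divisors $G',G''$ of two general sections, and put $G=(G'+G'')/2l$. For $0<\varepsilon<1$, the variety $Y'$ is a log resolution of the pair given by
\[
\Theta_\varepsilon=B+(1-\varepsilon)\Delta+\varepsilon G.
\]
The moving parts of $G'$ and $G''$ occur with coefficient less than $1$, and the log discrepancy of $E'_j$ is
\begin{equation}\label{eq:disc}
(1-\varepsilon)\big(A(E'_j)-\ord_{E'_j}\Delta\big)+\varepsilon\big(A(E'_j)-g(E'_j)\big).
\end{equation}
Let $S$ be the union of the special $E'_j$. It is nonempty, because $(X,B,\fa^{1/l})$ fails to be klt at some point of $T$, and this can be read off on $Y'$. By \eqref{eq:special} the components of $S$ have log discrepancy $0$. Let $E'_j$ be another component that meets $S$. The first term of \eqref{eq:disc} is nonnegative by \eqref{eq:sublc}. The second is positive, since $c(E'_j)$ meets $T$ and $E'_j$ is not special.

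Thus $S$ is open and closed in the union of the divisors of log discrepancy $\le0$ on $Y'$. By (N2) the image of $S$ in $X$ is open and closed in $\Nklt(X,\Theta_\varepsilon)$. Let $N$ be a connected component of this image. It does not depend on $\varepsilon$. By Step 3 it lies in $T$, it is mapped to a point by $\varphi_i$, and it misses $\dv(s)$.

By \eqref{eq:remove} the divisor $\Delta_\varepsilon=(1-\varepsilon)\big(\Delta-\frac1q\dv(s)\big)+\varepsilon G$ is effective. The set $\Nklt(X,B+\Delta_\varepsilon)$ is contained in $\Nklt(X,\Theta_\varepsilon)$ and agrees with it away from $\dv(s)$. So it has $N$ as a connected component. As $\varepsilon\to0$, the class of $\Delta_\varepsilon$ tends to $\alpha_1M_1+\alpha_2M_2-M_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:isolate}]
Take a minimizer, which exists and satisfies the inequalities of Proposition~\ref{prop:exist}. For (1), apply Proposition~\ref{prop:divisor} with $i=1$. It gives $\alpha=\alpha_1-1\le\nu+\delta$.

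For (2), suppose first that $\mu_2>\mu_0$. Then $\alpha_2=\tau$, and Proposition~\ref{prop:divisor} with $i=1$ gives $\beta=\tau$ and $\alpha=\alpha_1-1\le n+1-\tau+\delta$. This is case (a). If $\mu_2=\mu_0$, we apply it with $i=2$. Then $\beta=\alpha_2-1\le\tau-1$, and $N$ is a point because $\varphi_2$ is an embedding. This is case (b).
\end{proof}

\section{Global generation}

\subsection{The base point free theorem}\label{sec:proofC}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Write $D\sim f^*H$ with $f\colon X\to Z$ as in the base point free theorem, so that $\dim Z=\nu$. If $\nu=0$, then $D\sim0$, so assume $\nu\ge1$. The $\bQ$-divisor $(m-\nu)D-(K_X+B)$ is nef and big. By Kodaira's lemma we may add a small effective $\bQ$-Cartier divisor to $B$ so that it becomes ample while the pair stays klt. Then $(m-\nu-\delta)D-(K_X+B)$ is ample for some $\delta>0$.

Let $z\in Z$. As $H$ is ample and Cartier, Theorem~\ref{thm:isolate}(1) applies and gives an $\alpha\le\nu+\delta$ such that $\alpha D$ isolates a subset of $f^{-1}(z)$. The class $mD-(K_X+B)-\alpha D$ is ample. So $|mD|$ has no base point on $f^{-1}(z)$ by Lemma~\ref{lem:free}.
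\end{proof}

\subsection{Multiples of nef adjoint divisors}\label{sec:proofAB}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Again write $D\sim f^*H$ with $f\colon X\to Z$, where we may assume $\dim Z\ge1$. We have
\[
mD-(K_X+B)\equiv(m-a)D+tL .
\]
Let $z\in Z$. We show that $|mD|$ has no base point on the connected fibre $T=f^{-1}(z)$.

\smallskip\emph{Case 1: $T$ is a point $x$.}
A subvariety $V\ni x$ of dimension $d\ge1$ has $\dim f(V)=d$, so $(D^d\cdot V)$ is a positive integer. By \eqref{eq:KT} and $m-a+t\ge n+1$, the ample $\bQ$-divisor
\[
H'=\frac1{n+1}\big((m-a)D+tL\big)
\]
satisfies $(H'^d\cdot V)\ge1$. Apply Theorem~\ref{thm:isolate}(1) to the identity of $X$ and to $H'$. It gives an $\alpha<n+1$ such that $\alpha H'$ isolates $x$. The class $mD-(K_X+B)-\alpha H'\equiv(n+1-\alpha)H'$ is ample. So Lemma~\ref{lem:free}, again for the identity, shows that $x$ is not a base point.

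\smallskip\emph{Case 2: $T$ has positive dimension.}
Choose a rational $\varepsilon\in(0,1)$ such that $L'=L-\varepsilon D$ is ample. The divisors $L$ and $L'$ have the same degrees on subvarieties of $T$. Put $\delta=t\varepsilon/2$ and $\tau=t-\delta$. By Theorem~\ref{thm:isolate}(2) for $H$ and $L'$, there is a class $\xi=\alpha D+\beta L'$ that isolates some $N\subseteq T$ and satisfies (a) or (b).

In case (b), the set $N$ is a point and $\beta\le t-1-\delta$. Over $Z$, the class $-(K_X+B)-\xi-L'$ is numerically equivalent to $(t-\beta-1)L'$, so it is $f$-ample. This contradicts Lemma~\ref{lem:cost}.

Hence (a) holds, that is, $\beta=t-\delta$ and
\[
\alpha\le n+1-t+2\delta\le m-a+t\varepsilon.
\]
It follows that
\[
mD-(K_X+B)-\xi\equiv(m-a+t\varepsilon-\alpha)D+\delta L'
\]
is ample. Now Lemma~\ref{lem:free} shows that $|mD|$ has no base point on $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
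By \eqref{eq:KT}, the $\bQ$-divisor $L=\frac1t(L_1+\dots+L_t)$ has degree at least $1$ on every subvariety. Apply Theorem~\ref{thm:B} with $B=0$ and $a=1$.
\end{proof}

\section{Sharpness}\label{sec:examples}

We use well known weighted hypersurfaces of degree one.

\begin{proof}[Proof of Proposition~\ref{prop:D}]
Let $b\ge3$ be odd, and consider
\[
X=\{y^2=w^b+x_1^{2b}+\dots+x_n^{2b}\}\subseteq\bP(1,\dots,1,2,b),
\]
where the $x_j$ have weight $1$, and $w$ and $y$ have weights $2$ and $b$. The affine cone over $X$ is smooth outside its vertex, and $\bC^\times$ acts freely there. So $X$ is a smooth $n$-fold, $L=\dO_X(1)$ is an ample line bundle, and $K_X=(b-2-n)L$. The cone is normal, so the sections of $mL$ are given by the weighted forms of degree $m$. No monomial in $w$ and $y$ has degree $b-2$. Hence $[0:\dots:0:1:1]$ is a base point of $|(b-2)L|$.

Let $1\le t\le n$ with $n-t$ even, and take $b=n+3-t$. Then $K_X+tL=L$ is nef, while $m(K_X+tL)$ has a base point for $m=b-2=n+1-t$. So Theorem~\ref{thm:A} is sharp.

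Next take any odd $b\ge n+2$, and put $D=L$ and $a=b-1-n$. Then $aD-K_X=L$ is ample, while $mD$ has a base point for $m=b-2=a+n-1$. So Theorem~\ref{thm:C} is sharp.
\end{proof}

\end{document}
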